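# The tree property at all successors of singular cardinals, with global failure of SCH

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an inaccessible limit of supercompact cardinals we construct a model of ZFC in which every singular cardinal $\nu$ satisfies $2^\nu>\nu^+$ and $\nu^+$ has the tree property.

## 1. Introduction

Ben-Neria, Lambie-Hanson and Unger [BLU] start from a supercompact cardinal $\kappa$ with a weakly inaccessible cardinal above it. They force that $\kappa$ remains inaccessible and contains a club of singular cardinals $\nu$ at which both SCH and $\square^*_\nu$ fail. They ask whether the failure of $\square^*_\nu$ can be improved to the tree property at $\nu^+$.

The best related results known to me are these.

* Gitik [G1] obtained the failure of SCH and of approachability on a club by another method. An unpublished note [G2], which I cite from memory, adapts that method to the tree property. I therefore treat the club version of the question as known. For a single singular cardinal, the tree property together with the failure of SCH is due to Neeman [N] and, in uncountable cofinality, Sinapova [S].
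* Jakob and Poveda [JP] made approachability, and hence $\square^*_\nu$, fail at every singular cardinal. They describe the tree property at every successor of a singular as one of the principal challenges on the way to the tree property everywhere.
* Golshani and Hayut [GH] obtained the tree property on any countable initial segment of the successors of singulars. Adkisson [A] extended this to stronger tree properties and to set-length segments of several cofinalities.

We obtain the tree property at all successors of singulars, while SCH fails at all singular strong limit cardinals.

**Main Theorem.** Assume GCH, and let $\theta$ be an inaccessible limit of supercompact cardinals. There is a forcing extension in which $\theta$ is the least inaccessible cardinal and, for **every** singular cardinal $\nu<\theta$,

1. $2^\nu>\nu^+$, and
2. $\nu^+$ has the tree property.

The $V_\theta$ of the extension is the model of the abstract. Its uncountable strong limit cardinals form a club of singular cardinals, so the conclusion implies that of [BLU]. GCH can be arranged by a preliminary forcing [Me]. The large cardinal hypothesis is stronger than that of [BLU], as its authors anticipated for the tree property. We do not claim that all singular cardinals are strong limits, and we make no claim about approachability.

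**Method and credits.** Sections 2–5 prove a criterion for the tree property in which one collapse handles many singular cardinals at once. The collapse is a version of the forcing of [JP], which descends from [JL]. The proof uses the splitting argument of Magidor and Shelah [MS] and follows Neeman's strategy [N] of passing from branches for stems to true branches.

Sections 6–7 build the model by forcing with its initial segments. Limit stages are handled by a diagonal supercompact forcing in the tradition of [GS] and [BLU]. It has distinct critical points, as in [G1], and uses master conditions in place of guiding generics, in the spirit of [FW].

**Conventions.** "$\tau$-closed" and "$\tau$-complete" refer to families of size less than $\tau$. $\mathrm{RO}(P)$ is the Boolean completion of $P$. We use standard facts on iterations, Easton's lemma and lifting of embeddings [C].

## 2. The ground model

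For uncountable regular $\tau<z$, let $U(\tau,z)$ be the statement:

> Some $\tau$-directed closed poset $\mathbb H$ adds a $\tau$-complete ultrafilter on the ground model subsets of $z$ that contains all co-bounded sets.

This holds if $z$ is measurable. We can always take $|\mathbb H|\le 2^z$. Indeed, let $F_h$ be the filter of sets that $h$ forces into the ultrafilter. Pass to a subposet of size at most $2^z$ closed under choosing lower bounds and under choosing extensions that decide a given set. The union of the $F_h$ along a generic for the subposet is as required.

Let $\rho<\sigma$ be infinite regular cardinals. Call $(\sigma,\rho)$ *prepared* in a model $W$ if the following hold in $W$.

* **(P1)** $\sigma$ is supercompact, and GCH holds at and above $\sigma$.
* **(P2)** If $\tau\in(\sigma,\sigma^{+\rho})$ is a successor cardinal, then every $\tau^+$-directed closed poset, including the trivial one, forces $U(\tau,z)$ for all regular $z>\tau$.

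For such a pair put $\Theta=\sigma^{+\rho+2}$ and $\mathbb C=\mathrm{Add}(\sigma^{+3},\Theta)^W$. Then $\mathbb C$ is $\sigma^{+4}$-cc, preserves cardinals, and forces $2^{\sigma^{+3}}=2^{\sigma^{+\rho}}=\Theta$.

**Lemma 2.1.** There is a forcing extension $V$ in which $\theta$ is inaccessible and, for each regular $\rho<\theta$, unboundedly many supercompact $\sigma<\theta$ have the following property. There are an inner model $W$ in which $(\sigma,\rho)$ is prepared, and a $\mathbb C$-generic $C$ over $W$, such that $V_\chi=W[C]_\chi$, where $\chi$ is the least inaccessible above $\sigma$.

*Proof.* Use an Easton support iteration of length $\theta$ that treats each $\rho$ unboundedly often. At a step for $\rho$, choose a supercompact $\sigma>\rho$ above everything used so far. Above it choose supercompacts $s_\xi$, $\xi<\rho$, each above the supremum of the earlier ones. Then do three things.

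1. Make the supercompactness of $\sigma$ indestructible under $\sigma$-directed closed forcing [L]. Use a poset of size $\sigma$ that is directed closed beyond the earlier steps and their cardinals $\chi$.
2. Force with the full support iteration of $\mathrm{Col}(\tau_\xi,{<}s_\xi)$, $\xi<\rho$, where $\tau_\xi$ is the current $\sigma^{+\xi+1}$. Call the result $W$.
3. Force with $\mathbb C$.

The closure of the tails gives $V_\chi=W[C]_\chi$, the supercompactness of $\sigma$ in $W$ and $V$, and the inaccessibility of $\theta$. The usual counting of names gives the rest of (P1).

For (P2), let $\tau=\tau_\xi$ and $s=s_\xi$, so that $s=(\tau^+)^W$. Let $R$ be the part of step 2 after $\xi$, followed by the given poset. It is $s$-directed closed. In the model just before $\mathrm{Col}(\tau,{<}s)$, take a supercompactness embedding $j$ with critical point $s$ and degree above $|R|$ and $z$. By absorption [C, §14],
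$$j(\mathrm{Col}(\tau,{<}s))\simeq \mathrm{Col}(\tau,{<}s)*\dot R*\mathrm{Col}(\tau,{<}j(s)).$$
Force with the last factor, and then with $j(R)$ below a master condition. This forcing is $\tau$-directed closed and lifts $j$. The ultrafilter is $\{A\subseteq z:\sup j[z]\in j(A)\}$. ∎

## 3. A lemma on tree orders

A *tree order* on $\mu$ is a transitive relation $\prec$, contained in the order of the ordinals, in which the predecessors of each point form a chain. A *branch* is an unbounded, downward closed chain. Distinct branches have bounded intersection.

**Lemma 3.1.** Let $\delta<\tau<\mu$ be uncountable regular cardinals and assume $U(\tau,\mu)$. Let $K$ be $\delta$-cc and let $\prec$ be a $K$-name for a tree order on $\mu$. Then there are $\alpha_0<\mu$, a name $\dot{\mathcal F}$, and ordinals $\beta_\xi(\alpha)\in(\alpha,\mu)$ for $\xi<\delta$ and $\alpha_0\le\alpha<\mu$, such that $K$ forces:

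* (i) $\dot{\mathcal F}$ is a possibly empty set of branches that are pairwise disjoint on $[\alpha_0,\mu)$;
* (ii) if $\alpha\ge\alpha_0$ and $\alpha\prec\beta_\xi(\alpha)$ for two different $\xi$, then $\alpha\in\bigcup\dot{\mathcal F}$.

*Proof.* Call the ground model $W$. Force with the full support power $\mathbb H^\delta$ of a witness to $U(\tau,\mu)$. We obtain $H=\langle H_\xi:\xi<\delta\rangle$ and ultrafilters $D_\xi$. The algebra $\mathrm{RO}(K)$ remains complete and $\delta$-cc, and $\mu$ has cofinality at least $\tau$, even after forcing with $K$.

By the chain condition and the completeness of $D_\xi$, the family
$$\Big\{\bigvee_{\beta\in X}\|\alpha\prec\beta\| : X\in D_\xi\Big\}$$
has a least element $e^\xi_\alpha$. Let $G$ be $K$-generic over $W[H]$, and put $E_\xi=\{\alpha:e^\xi_\alpha\in G\}\in W[H_\xi][G]$.

*The set $E_\xi$ has no antichain of size $\delta$.* Suppose $b$ forces that $\langle\dot\alpha_i:i<\delta\rangle$ enumerates one. Choose nonzero $b_i\le b$ deciding $\dot\alpha_i=\alpha_i$. Since $b_i\le e^\xi_{\alpha_i}$, the set of $\beta$ with $b_i\wedge\|\alpha_i\prec\beta\|\ne0$ belongs to $D_\xi$. Take $\beta$ in all these sets. The elements $b_i\wedge\|\alpha_i\prec\beta\|$ are pairwise incompatible, contradicting the $\delta$-cc.

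*A final segment of $E_\xi$ is covered by a set $\mathcal F_\xi\in W[H_\xi][G]$ of fewer than $\delta$ branches.* Call a point of $E_\xi$ short if its successors in $E_\xi$ are bounded. The minimal short points form an antichain, so the short points are bounded. Let $E$ be the part of $E_\xi$ above a bound.

Suppose unboundedly many points of $E$ have two incomparable successors in $E$. Choose such points $\alpha_i$, $i<\delta$, with incomparable successors $\alpha_i^0,\alpha_i^1$, each triple lying above the earlier ones. Let $\beta<\mu$ bound them all. Each $\alpha_i^n$ lies below a minimal point of $E\setminus\beta$, and there are fewer than $\delta$ minimal points. So some $i<i'$ use the same pair of minimal points. Then $\alpha_i^0,\alpha_i^1\prec\alpha_{i'}$, a contradiction.

Hence comparability is an equivalence relation on a final segment of $E$. It has fewer than $\delta$ classes, each an unbounded chain. Their downward closures form $\mathcal F_\xi$.

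Let $\mathcal F$ consist of the branches that belong to at least two of the $\mathcal F_\xi$. By mutual genericity each of them lies in $W[G]$. By Easton's lemma, $\mathcal F\in W[G]$. For large enough $\alpha_0$, clause (i) holds and
$$(E_\xi\cap E_{\xi'})\setminus\alpha_0\subseteq\bigcup\mathcal F\qquad(\xi\ne\xi').$$
By the $\delta$-cc, we can choose $\alpha_0$ independently of $G$. Mixing fewer than $\delta$ names from $W$, we can also choose $\dot{\mathcal F}\in W$.

Given $\alpha\geq\alpha_0$, choose $\beta_\xi>\alpha$ in a set of $D_\xi$ at which $e_\alpha^\xi$ is attained. For $\xi\neq\xi'$,
$$\|\alpha\prec\beta_\xi\|\wedge\|\alpha\prec\beta_{\xi'}\|\le\|\alpha\in\textstyle\bigcup\dot{\mathcal F}\|.$$
The sequence $\langle\beta_\xi:\xi<\delta\rangle$ lies in $W$, and these inequalities and (i) are absolute to $W$. So in $W$ we can choose such a sequence for every $\alpha\ge\alpha_0$. ∎

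## 4. The collapse

A poset with an additional order $\le^*\ \subseteq\ \le$ has the *Prikry property* if every statement can be decided by a $\le^*$-extension of any given condition. Such extensions are called *direct*.

**Lemma 4.1.** Suppose $L$ has the Prikry property, $\le^*$ is $\lambda^+$-closed, and $|\mathbb S|\le\lambda$. Let $\dot Y$ be an $\mathbb S\times L$-name for a subset of $\lambda$. Then every $l\in L$ has a direct extension $l'$ such that $(1,l')\Vdash\dot Y=\dot Z$ for some $\mathbb S$-name $\dot Z$.

*Proof.* For each $(s,\xi)\in\mathbb S\times\lambda$, directly decide whether some $l''$ in the $L$-generic satisfies $(s,l'')\Vdash\xi\in\dot Y$. The positive answers define $\dot Z$. ∎

Let $(\sigma,\rho)$ be prepared in $W$, and let $\tau<\sigma$ be uncountable and regular. In $W$, define by recursion on $\iota<\sigma$
$$\tau_\iota=\big(2^{\tau+\sup_{\iota'<\iota}z_{\iota'}}\big)^{+3},\qquad z_\iota=\text{the least regular }z>\tau_\iota\text{ with }U(\tau_\iota,z).$$
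Since $\sigma$ is an inaccessible limit of measurables, $z_\iota<\sigma$. Fix witnesses $\mathbb H_\iota,\dot D_\iota$ with $|\mathbb H_\iota|\le2^{z_\iota}$.

A condition in $\mathbb M$ is a function $m$ on $\sigma$. For finitely many $\iota$, $m(\iota)$ is an ordinal below $z_\iota$. For all other $\iota$, it is a pair $(h,A)$ with $h\in\mathbb H_\iota$ and $h\Vdash A\in\dot D_\iota$. To extend, we may strengthen each $h$, shrink each $A$, and replace finitely many pairs $(h,A)$ by ordinals in $A$. The extension is direct if no pair is replaced.

We have $|\mathbb M\restriction\iota|<\tau_\iota$ and $|\mathbb M\restriction(\iota+1)|\le2^{z_\iota}$. Direct extension on the coordinates $\ge\iota$ is $\tau_\iota$-directed closed. Put
$$L(\tau,\sigma)=\mathbb M*\dot{\mathrm{Col}}(\tau,\sigma).$$
An extension in $L(\tau,\sigma)$ is direct if its $\mathbb M$-part is direct.

**Lemma 4.2.** $L(\tau,\sigma)$ has the Prikry property, its direct order is $\tau$-closed, it has size at most $\sigma^{++}$, and it forces $|\sigma|\le\tau$.

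*Proof.* Only the Prikry property needs an argument. Consider first $\mathbb M$, a condition, and a statement $\varphi$.

For each $\iota$ in turn, directly extend the part above $\iota$ to arrange the following for every $s\in\mathbb M\restriction(\iota+1)$: if $s$ together with some direct extension of that part decides $\varphi$, then $s$ together with that part already does. Coordinate $\iota$ changes fewer than $\tau_\iota$ times, so we obtain a condition $m$.

For each $\iota$ where $m(\iota)$ is a pair, and each $s\in\mathbb M\restriction\iota$, partition $z_\iota$ according to whether $s^\frown\zeta^\frown m_{>\iota}$ forces $\varphi$, forces $\neg\varphi$, or does neither. Extend $m(\iota)$ so that its set is homogeneous for all these partitions. Call the result $m'$.

Let $r\le m'$ decide $\varphi$ with as few new ordinals as possible. If $\iota$ were its last new ordinal coordinate, then $(r\restriction(\iota+1))^\frown m_{>\iota}$ would decide $\varphi$. By homogeneity, so would $(r\restriction\iota)^\frown m'_{\ge\iota}$, contradicting minimality. Thus $r\le^*m'$.

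In particular $\mathbb M$ adds no subsets of $\tau$. For $L(\tau,\sigma)$, first strengthen the collapse name so that it is forced to decide $\varphi$. Then directly extend the $\mathbb M$-part to decide which way. ∎

These properties persist in $W[C]$ and in $V$, which have the same subsets of $\sigma^{++}$ as $W$.

## 5. A criterion for the tree property

**Theorem 5.1.** Let $(\sigma,\rho)$ be prepared in $W$ and let $C$ be $\mathbb C$-generic. Let $\gamma\le\rho$ be a limit ordinal, $\nu=\sigma^{+\gamma}$ and $\mu=\nu^+$. In $W[C]$, suppose we have complete Boolean algebras $B$ and $B_k$, homomorphisms $h_k:B\to B_k$, and nondecreasing cardinals $\lambda_k\in[\rho,\nu)$, for $k<\gamma$, such that:

* (a) $h_k$ preserves joins of size at most $\lambda_k$;
* (b) $\ker h_k\supseteq\ker h_i$ for $k<i$, and $\bigcap_k\ker h_k=\{0\}$;
* (c) $B_k\setminus\{0\}$ is a union of fewer than $\nu$ proper $\rho^+$-complete filters;
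* (d) $B_0$ is the completion of $\mathbb S\times L$ below some condition, where $L=L(\tau,\sigma)$, $\rho<\tau<\sigma$ and $|\mathbb S|<\tau$.

Let $\lambda=\sup_k\lambda_k$. Then $B$ does not force the existence of a tree of height $\mu$ with levels of size at most $\lambda$ and no cofinal branch.

*Proof.* Suppose $B$ forces that $\dot T$ is such a tree. Taking $\lambda$ disjoint copies, we may assume that level $\alpha$ is $\{\alpha\}\times\lambda$. We write $<$ for the order of $\dot T$.

Restrict $\mathbb C$ below a condition that forces all this. We may assume that the condition decides the $\lambda_k$, the numbers of filters in (c), and the data in (d). Work in $W$.

Let $\mathbf B$ and $\mathbf B_k$ be the completions of $\mathbb C*\dot B$ and $\mathbb C*\dot B_k$, viewed as algebras of $\mathbb C$-names. The induced maps $h_k:\mathbf B\to\mathbf B_k$ satisfy (a) and (b). Each $\mathbf B_k$ is $\delta$-cc for some $\delta<\nu$. By (b) and (c), $\mathbf B$ is $\mu$-cc.

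For a generic $G\subseteq\mathbf B_k$, let $u<_kv$ mean $h_k\|u<v\|\in G$. This relation is transitive and raises levels, and the predecessors of each node form a chain.

A *thread* is a set of $\mu$ pairs $(b,u)$, with $0\ne b\in\mathbf B$ and the nodes $u$ on distinct levels, such that
$$b\wedge b'\le\|u<u'\|$$
whenever $(b,u),(b',u')$ belong to it and $u$ has the lower level. A *$k$-thread* is defined in the same way using $\mathbf B_k$ and $h_k\|u<u'\|$.

There is no thread in $W$. Otherwise, by the $\mu$-cc, some generic would contain $\mu$ of its Boolean values, giving a cofinal branch of $\dot T$.

Call $\mathbb U\in W$ *tame* if it is $\rho^+$-closed and, for unboundedly many cardinals $\varepsilon\in(\sigma,\nu)$,
$$\mathbb U\cong\mathbb U_0\times\mathbb U_1,\qquad|\mathbb U_0|\le\varepsilon,\qquad\mathbb U_1\text{ is }\varepsilon^{+3}\text{-directed closed}.$$
Call these $\varepsilon$ *cuts*. The trivial poset is tame. Let $H=H_0\times H_1$ be generic for a tame poset. The cofinality of $\mu$ in $W[H]$ exceeds every cut, so $\mu$ remains regular. We use two observations.

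**(O1)** If $K\in W$ is $\varepsilon^+$-cc for a cut $\varepsilon$, then by (P2) Lemma 3.1 applies in $W[H_1]$ to $\mathbb U_0\times K$, with $\varepsilon^+,\varepsilon^{++}$ in the roles of $\delta,\tau$. So its conclusion holds for $K$ over $W[H]$. Likewise, it holds for $B_k$ over $W[H][C]$.

**(O2)** Suppose $K'$ is $\mu$-Knaster in $W[H]$, and $\mathbf B_k\times K'$ can add a $<_k$-chain with unbounded levels over $W[H]$. Then $W[H]$ contains a $k$-thread. To see this, choose conditions that put nodes of increasing levels into the chain, and thin out until their $K'$-parts are pairwise compatible.

**Claim 1.** If a tame extension $W[H]$ contains a $k$-thread, then it contains a thread.

*Proof.* For each pair $(b,u)$ of the $k$-thread, choose a condition of $\mathbb C$ forcing $b$ into one of the filters in (c). We may assume that the filter is always the same. Since $\mathbb C$ is $\mu$-cc in $W[H]$, some generic $C$ contains $\mu$ of these conditions.

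In $W[H][C]$ we therefore have a filter $F$ from (c) and nodes $u_\alpha$, $\alpha<\mu$, with
$$h_k\|u_\alpha<u_\beta\|\in F\qquad(\alpha<\beta).$$
For each $i<\gamma$, apply (O1) to $B_i$ and the order given by $\alpha\prec\beta$ iff $u_\alpha<_iu_\beta$. We obtain $\alpha_0^i$, $\dot{\mathcal F}^i$ and $\beta^i_\xi(\alpha)$. Fix $\alpha^*<\mu$ above all $\alpha^i_0$. For $\alpha>\alpha^*$, put
$$\psi_\alpha=\|u_{\alpha^*}<u_\alpha\|\wedge\bigwedge_{i<\gamma,\ \xi<2}\|u_\alpha<u_{\beta^i_\xi(\alpha)}\|.$$
No new $\rho$-sequences have been added, so this meet can be taken in $W[C]$. By (a), $h_k(\psi_\alpha)\in F$. Thus $\psi_\alpha\ne0$.

Let $\alpha^*<\alpha<\alpha'$, and consider a $B_i$-generic containing $h_i(\psi_\alpha\wedge\psi_{\alpha'})$. Both $\alpha$ and $\alpha'$ lie on branches in $\mathcal F^i$. Both branches contain $\alpha^*$, so they are equal, and $u_\alpha<_iu_{\alpha'}$. As this holds for every $i$, (b) gives
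$$\psi_\alpha\wedge\psi_{\alpha'}\le\|u_\alpha<u_{\alpha'}\|.$$

Back in $W[H]$, work below a condition of $\mathbb C$ forcing this. For each $\alpha>\alpha^*$, choose $c_\alpha$ deciding $u_\alpha$ and a name $\dot\psi_\alpha\in W$ for $\psi_\alpha$. After thinning to make the levels increase, the pairs $((c_\alpha,\dot\psi_\alpha),u_\alpha)$ form a thread. ∎

In particular, $W$ contains no $k$-thread.

**Claim 2.** No tame poset adds a thread. Hence none adds a $k$-thread.

*Proof.* Suppose a tame $\mathbb U$ forces that $\dot X$ is a thread. Call $(b,u)$ *possible for* $v\in\mathbb U$ if some extension of $v$ forces it into $\dot X$. Call $v,v'$ *$(k,\beta)$-separated* if
$$h_k\big(b\wedge\|w<u\|\wedge b'\wedge\|w<u'\|\big)=0$$
whenever $(b,u)$ is possible for $v$, $(b',u')$ is possible for $v'$, and $w$ has level at least $\beta$.

We first show that for all $v\in\mathbb U$, $k<\gamma$ and $\varepsilon<\nu$, there are $\beta<\mu$ and $\varepsilon$ pairwise $(k,\beta)$-separated extensions of $v$.

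Increase $\varepsilon$ to a cut such that $\mathbf B_k$ is $\varepsilon^+$-cc, and write $v=(v^0,v^1)$. Force with the full support product of $\varepsilon$ copies of $\mathbb U_1$ below $v^1$, obtaining $H^\xi$, $\xi<\varepsilon$. Then force with $\mathbf B_k\times\mathbb U_0^2$ below $(1,v^0,v^0)$, obtaining $G\times H_0\times H_0'$. The set
$$Z_\xi=\{w:\ h_k(b\wedge\|w<u\|)\in G\text{ for some }(b,u)\in\dot X^{H_0\times H^\xi}\}$$
is a downward closed $<_k$-chain. Define $Z'_\xi$ in the same way from $H_0'\times H^\xi$.

If $\xi\ne\xi'$ and $Z_\xi\cap Z'_{\xi'}$ has unbounded levels, then the two chains are equal. By mutual genericity they lie in $W[G][H_0][H_0']$. By (O2), $W$ then contains a $k$-thread, which is impossible.

So all these intersections are bounded. Since $\mathbf B_k\times\mathbb U_0^2$ is $\varepsilon^+$-cc, some condition $\langle v^1_\xi:\xi<\varepsilon\rangle$ of the closed product forces that a single $\beta<\mu$ strictly bounds them all. The conditions $(v^0,v^1_\xi)$ are as required.

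Now use $\rho^+$-closure to build a tree of conditions $v_g$, for $g\in\prod_{i<k}\sigma^{+i}$ and $k\le\gamma$, decreasing along branches. Arrange that the immediate successors of each $g$ of length $k$ are pairwise $(k,\beta_g)$-separated. By GCH there are fewer than $\nu$ sequences of each length $k<\gamma$. So one $\beta<\mu$ bounds all the $\beta_g$. By König's theorem there are at least $\mu$ sequences of length $\gamma$.

For each $g$ of length $\gamma$, choose $(b_g,u_g)$ possible for $v_g$, with $u_g$ above level $\beta$. Choose $w_g$ on level $\beta$ with $a_g=b_g\wedge\|w_g<u_g\|\ne0$, and choose $k_g$ with $h_{k_g}(a_g)\ne0$. There are $\mu$ sequences with the same $w_g$, the same $k_g=k$, and the same $g\restriction k$.

Any two of them first differ at some $i\ge k$. Thus $h_i(a_g\wedge a_{g'})=0$, and $h_k(a_g\wedge a_{g'})=0$ by (b). This contradicts the chain condition of $\mathbf B_k$. ∎

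Call $\alpha<\beta<\mu$ *$k$-adjacent* if $h_k\|(\alpha,\xi)<(\beta,\zeta)\|\ne0$ for some $\xi,\zeta<\lambda_k$. A set is *$k$-independent* if no two of its members are $k$-adjacent.

**Claim 3.** In a tame extension, every unbounded $X\subseteq\mu$ has $k$-independent subsets of every size below $\nu$, for every $k$.

*Proof.* Suppose $X$ has none of size $\varepsilon$. We may assume that $\varepsilon\ge\lambda_k$ is a cut and that $\mathbf B_k$ is $\varepsilon^+$-cc. For $\eta<\mu$, let $Y_\eta$ be a maximal $k$-independent subset of the part of $X$ above all earlier $Y_{\eta'}$. By maximality, if $\eta<\eta'$, then some member of $Y_\eta$ is $k$-adjacent to some member of $Y_{\eta'}$.

Let $K'$ be the poset of finite partial functions from $\mu$ to $\varepsilon$. It is both $\varepsilon^+$-Knaster and $\mu$-Knaster. Through fixed surjections from $\varepsilon$, it chooses a node $u_\eta\in Y_\eta\times\lambda_k$ for every $\eta$. In the extension by $\mathbf B_k\times K'$, let $\eta\prec\eta'$ iff $u_\eta<_ku_{\eta'}$. Then $\|\eta\prec\eta'\|\ne0$ for all $\eta<\eta'$.

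Apply (O1). Two of the $\varepsilon^+$ values $\|\alpha_0\prec\beta_\xi(\alpha_0)\|$ are compatible, so some condition forces $\dot{\mathcal F}\ne\emptyset$. By (O2) there is a $k$-thread, contradicting Claim 2. ∎

**The contradiction.** For $\alpha<\beta<\mu$, let $\dot d(\alpha,\beta)$ be the $\mathbf B_0$-name for the least $k$ with
$$h_0\Big(\bigvee_{\xi<\lambda_k}\|(\alpha,\xi)<(\beta,0)\|\Big)\in\dot G.$$
Such a $k$ exists by (a). Suppose some condition forces $\dot d(\alpha,\beta)=\dot d(\alpha',\beta)=k$, where $\alpha<\alpha'<\beta$. Then $\bigvee_{\xi,\zeta<\lambda_k}\|(\alpha,\xi)<(\alpha',\zeta)\|$ is outside $\ker h_0$, and hence outside $\ker h_k$. By (a), $\alpha$ and $\alpha'$ are $k$-adjacent.

Let $j:W\to M$ witness that $\sigma$ is $\mu$-supercompact. For $\alpha<\mu$, put
$$\dot f(\alpha)=j(\dot d)(j(\alpha),\sup j[\mu]).$$
By (d), this is a $j(\mathbb C)\times\mathbb S\times j(L)$-name in $M$, below the image of the given condition. We work below that image. By elementarity, any two ordinals that a condition forces to have the same value $k$ are $k$-adjacent. The closure of $j(\mathbb C)$ in $M$ exceeds $\mu$ and $|\mathbb S\times j(L)|$. So, after fixing a condition of $j(\mathbb C)$, we may regard $\dot f$ as an $\mathbb S\times j(L)$-name.

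Say that $l$ *gives $\alpha$ the colour* $(s,k)$ if $(s,l)\Vdash\dot f(\alpha)=k$. There are fewer than $\tau$ colours. By Lemma 4.2, for every $\alpha$, every $l$ has a direct extension that gives $\alpha$ a colour. Consequently there are $l_1=(m_1,\dot c_1)$ and a colour $(s,k)$ such that:

> $(*)$ For every $l\le^*l_1$, unboundedly many $\alpha<\mu$ are given the colour $(s,k)$ by some direct extension of $l$.

Otherwise we could eliminate the colours one at a time along a $\le^*$-decreasing sequence, and a lower bound would give a contradiction.

Use the notation $z_\iota,\tau_\iota$ for $j(\mathbb M)$. If $\iota\ge\sigma$ and $\sup_{\iota'<\iota}z_{\iota'}<\nu$, then $z_\iota=\tau_\iota^+<\nu$, by (P1), (P2) and the closure of $M$. So the $z_\iota$ below $\nu$ are cofinal in $\nu$. Choose $z=z_\iota<\nu$ such that $m_1(\iota)$ is a pair, $z>\lambda_k$, and $\mathbf B_k$ is $z$-cc.

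Let $\mathbb U$ be the poset of direct extensions of the part of $m_1$ above $\iota$. It is tame in $W$, with cuts $2^{z_{\iota'}}$. Let $H$ be generic for it. Let $X$ be the set of $\alpha$ given the colour $(s,k)$ by some $(m,\dot c)\le^*l_1$ with $m_{>\iota}\in H$. By $(*)$ and density, $X$ is unbounded.

By Claim 3, $X$ has a $k$-independent subset of size $(2^z)^+$. Choose $z$ of its members $\alpha_\zeta$, $\zeta<z$, with witnesses $(m_\zeta,\dot c_\zeta)$ for which all the $m_\zeta\restriction(\iota+1)$ are equal. By closure, this sequence lies in $M$, and the $m_\zeta$ have a common direct extension $m^*$.

Let $\dot c^*$ be the name that equals $\dot c_\zeta$ when the generic ordinal at coordinate $\iota$ is $\zeta$. Then $(m^*,\dot c^*)\le^*l_1$. By $(*)$, some direct extension $(m',\dot c')$ of it gives the colour $(s,k)$ to some $\beta>\sup_\zeta\alpha_\zeta$.

Write $m'(\iota)=(h,A)$, so that $|A|=z$. For $\zeta\in A$, putting $\zeta$ at coordinate $\iota$ gives a common extension of $(m',\dot c')$ and $(m_\zeta,\dot c_\zeta)$. Hence $\alpha_\zeta$ and $\beta$ are $k$-adjacent.

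Since $z>\lambda_k$ is regular, $z$ of these adjacencies are witnessed by the same node on level $\beta$. By the $z$-cc, two of the witnessing Boolean values are compatible. The corresponding $\alpha_\zeta$ and $\alpha_{\zeta'}$ are then $k$-adjacent, contradicting independence. ∎

## 6. Forcing with initial segments

From now on, work in the model $V$ of Lemma 2.1. Let $\Phi(\eta)$ be the statement:

> $\eta$ is an infinite cardinal, and for every uncountable limit cardinal $\nu\le\eta$: $\nu$ is singular, $\nu^{++}\le\eta$, $2^\nu>\nu^+$, and $\nu^+$ has the tree property.

Its truth depends only on the power set of $\eta$.

A *stage* is a triple $t=(B_t,\eta_t,\dot A_t)\in V_\theta$ such that:

* $B_t$ is a complete Boolean algebra forcing $\Phi(\eta_t)$;
* $\dot A_t$ names a function $\eta_t\to2$, and the values $\|\dot A_t(\xi)=1\|$ completely generate $B_t$.

There is a trivial stage with $\eta_t=\omega$. A *$t$-code* is a function $A=\dot A_t^G$, where $G$ is $B_t$-generic over $V$. The code determines $G$, and $V[A]=V[G]$.

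Put $t'\le t$ if $\eta_{t'}\ge\eta_t$ and $B_{t'}$ forces that $\dot A_{t'}\restriction\eta_t$ is a $t$-code and that every subset of $\eta_t$ lies in $V[\dot A_{t'}\restriction\eta_t]$. This defines a preorder $\mathbb T$ on the stages. For nonzero $b\in B_t$, restriction below $b$ gives a stage $t\restriction b\le t$.

**Proposition 6.1.** Let $t$ be a stage, let $\rho<\theta$ be regular, and let $D_k\subseteq\mathbb T$ be dense open for $k<\rho$. There is $t^*\le t$ with $\eta_{t^*}>\rho$ such that, for every $k$, the set $\{b:t^*\restriction b\in D_k\}$ is dense in $B_{t^*}$.

We prove this in Section 7.

*Proof of the Main Theorem.* Let $\mathcal G$ be $\mathbb T$-generic over $V$. If $\mathcal A$ is a maximal antichain of $B_t$, then $\{t\restriction b:b\in\mathcal A\}$ is a maximal antichain below $t$. Indeed, a code determines its generic, and any $t'\le t$ can be restricted so as to decide which member of $\mathcal A$ that generic contains.

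Thus, for $t\in\mathcal G$, the set $G_t=\{b:t\restriction b\in\mathcal G\}$ is $B_t$-generic over $V$. For the same reason, if $t'\le t$ are both in $\mathcal G$, then the code of $G_{t'}$ extends the code of $G_t$.

Apply Proposition 6.1 to the dense sets deciding the values of a name for a function from $\rho$ to the ordinals. It follows that every such function in $V[\mathcal G]$ lies in $V[G_{t^*}]$ for some $t^*\in\mathcal G$. So $\theta$ remains regular.

If $t\in\mathcal G$, then each subset of $\eta_t$ lies in some $V[G_{t^*}]$ with $t^*\le t$ in $\mathcal G$, and hence in $V[G_t]$. The $\eta_t$ for $t\in\mathcal G$ are unbounded in $\theta$. Therefore $\theta$ remains a strong limit, and $\Phi(\eta)$ holds in $V[\mathcal G]$ for unboundedly many $\eta<\theta$. This proves the theorem. ∎

## 7. Proof of Proposition 6.1

### Parameters

For each stage $u$ and each $k<\rho$, we choose a $B_u$-name $\dot R_{k,u}$ as follows. Given $b\ne0$, take $u'\le u\restriction b$ in $D_k$. Restriction of codes gives a complete embedding of $B_u\restriction b'$ into $B_{u'}$ for some nonzero $b'\le b$. Choose a maximal antichain of such $b'$, and let $\dot R_{k,u}$ name the corresponding quotient forcing.

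Thus a generic for $B_u*\dot R_{k,u}$ selects a stage $u'\le u$ in $D_k$. The extension is generated by a $u'$-code that extends the $u$-code. The quotient adds no subsets of $\eta_u$.

Choose cardinals $\rho<\kappa_0<\lambda_0<\kappa_1<\lambda_1<\cdots$ below $\theta$, indexed by $k<\rho$, such that:

* $t\in V_{\kappa_0}$, and $\kappa_k$ is supercompact and greater than $\sup_{m<k}\lambda_m$;
* $\lambda_k$ is inaccessible, and for every stage $u\in V_{\kappa_k}$, the name $\dot R_{k,u}$ and the set of stages $u'$ used in it lie in $V_{\lambda_k}$.

For $u\in V_{\kappa_k}$, put
$$\dot Q_{k,u}=\dot R_{k,u}*\dot{\mathrm{Col}}(\eta_{u'}^+,\lambda_k).$$
The collapse adds no subsets of $\eta_{u'}$, and $B_u*\dot Q_{k,u}$ has size at most $\lambda_k$.

Take $\sigma>\sup_k\lambda_k$ as in Lemma 2.1, with its $W,C,\Theta,\chi$. Put $L_k=L(\lambda_k^+,\sigma)$ and $\Lambda_k=\sigma^{+k+2}$. Then $\Lambda_k^{<\kappa_k}=\Lambda_k$ and $2^{\Lambda_k}\le\Theta$. For $k>0$, fix a $\chi$-supercompactness embedding $j_k:V\to M_k$ with critical point $\kappa_k$.

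### The diagonal forcing

We define by recursion posets $K_k=\mathbb S_k\times L_k$ of size at most $\Lambda_k$, for $k<\rho$. From the data for $k<\gamma$, where $0<\gamma\le\rho$, we define a poset $P_\gamma$ and a stage
$$t_\gamma=(\mathrm{RO}(P_\gamma),\Theta,\dot A_{t_\gamma}).$$
Elements of $K_k$ are called *stems of level $k$*, and $K_{<\gamma}$ is the disjoint union of the $K_k$ for $k<\gamma$.

At level $k$ there will be a set $X_k$ of *points*. Each point $x$ carries a poset $P_x$ and a stage $u_x\in V_{\kappa_k}$ whose algebra is $\mathrm{RO}(P_x)$. We let $\mathbb S_k$ be the disjoint sum of the posets $P_x*\dot Q_{k,u_x}$ for $x\in X_k$. So a stem has the form $(x,r,\dot q,l)$, and stems with different points are incompatible.

**Level 0.** There is one point $x$, with $u_x=t$ and $P_x=B_t\setminus\{0\}$.

**Level $k>0$.** A *$k$-model* is an $N\prec V_\chi$ of size less than $\kappa_k$ such that:

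* $N\cap V_{\kappa_k}=V_\kappa$ for some $\kappa>\sup_{m<k}\lambda_m$;
* the transitive collapse $\pi_N$ maps $N$ onto a rank initial segment of $V$;
* $N$ contains $P_k$, $t_k$, and the sequence of posets, sets of points, and names used at the levels below $k$.

The point $x$ of $N$ is the triple
$$\pi_x=\pi_N\restriction\big(N\cap(K_{<k}\cup\Lambda_k)\big),\qquad P_x=\pi_N(P_k),\qquad u_x=\pi_N(t_k).$$
By elementarity and absoluteness, $u_x$ is a stage. Let $X_k$ be the set of these points. Then $|X_k|\le\Lambda_k^{<\kappa_k}=\Lambda_k$.

In $M_k$, the set $j_k[V_\chi]$ is a $k$-model. Its point $x^*$ satisfies $P_{x^*}=P_k$ and $u_{x^*}=t_k$, and $\pi_{x^*}$ is the inverse of $j_k\restriction(K_{<k}\cup\Lambda_k)$. The part of $j_k(K_k)$ with point $x^*$ has the form $(P_k*\dot Q^*)\times j_k(L_k)$, where $\dot Q^*$ adds no subsets of $\Theta$ over $M_k^{P_k}$.

There are at most $\Theta$ regular open sets $O\subseteq K_k$. In $M_k$, consider the name for the set of those $O$ such that the generic meets $j_k(O)$. By Lemma 4.1, some $l^*$ reduces it to a $P_k*\dot Q^*$-name. By the maximum principle, some $\dot q^*$ then reduces it to a $P_k$-name. For $r\in P_k$, put
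$$c_k(r)=(x^*,r,\dot q^*,l^*).$$
This choice gives the following property.

> **(S)** If $O\subseteq K_k$ is regular open and $c_k(r)$ has an extension in $j_k(O)$, then $c_k(r')\in j_k(O)$ for some $r'\le r$.

**Conditions.** For $p\subseteq K_{<\gamma}$, write $p_{<k}=p\cap K_{<k}$. A condition of $P_\gamma$ is a nonempty $p\subseteq K_{<\gamma}$, downward closed in each $K_k$, such that for all $k<\gamma$,
$$p_{<k}\ne\emptyset\quad\Longrightarrow\quad p_{<k}\in P_k\ \text{ and }\ c_k(p_{<k})\in j_k(p).$$
The order is inclusion. So a condition is the set of stems that it allows. The weakest condition is $K_{<\gamma}$, and $|P_\gamma|\le\Theta$.

To continue the recursion we must define $t_\gamma$. We do so after the next two lemmas. Throughout, we assume Lemmas 7.1–7.3 for all smaller $\gamma$.

Two facts will be used repeatedly.

* **(F1)** A condition that meets $K_m$ meets $K_k$ for all $k\in[m,\gamma)$.
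* **(F2)** If $p^i$, $i<\lambda_m$, are conditions, then $p=\big(\bigcap_ip^i\big)\setminus K_{<m}$ is a condition if it is nonempty.

(F1) follows from the definition and elementarity. For (F2), use induction on $k$. If $p_{<k}\ne\emptyset$, then $k>m$, and $c_k(p_{<k})\le c_k(p^i_{<k})\in j_k(p^i)$ for all $i$. This suffices because $\lambda_m<\kappa_k$.

In particular, two conditions are compatible exactly when they intersect.

For $b\in\mathrm{RO}(P_\gamma)$, let $O(b)$ be the union of all conditions below $b$. Put $h_m(b)=O(b)\cap K_m$.

**Lemma 7.1.** For $m<\gamma$, the map $h_m$ is a homomorphism from $\mathrm{RO}(P_\gamma)$ to $\mathrm{RO}(K_m)$ that preserves meets and joins of size at most $\lambda_m$. The kernels decrease and have intersection $\{0\}$.

*Proof.* Let $b\ne0$. Let $O$ be the set of stems below which $O(b)$ is dense, within their level. It is regular open in each level. We first show:

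> $(\dagger)$ If $p\in P_k$ and every extension of $p$ in $P_k$ meets $O(b)$, then $c_k(p)\in j_k(O)$.

Take $(x^*,r,\dot q,l)\le c_k(p)$. Then $r$ meets some condition $p'\le b$, and
$$(x^*,r\cap p',\dot q,l)\le c_k(p'_{<k})\in j_k(p').$$
So $j_k(O(b))$ is dense below $c_k(p)$, which proves $(\dagger)$.

By $(\dagger)$ and induction on the levels, $O$ is a condition. Every extension of $O$ meets $O(b)$, so $O\le b$. Hence $O(b)=O$. Thus $O(b)$ is a condition and is regular open in each level.

The sets $O(b)$ and $O(\neg b)$ are disjoint. Let $p$ be the set of stems with no extension in either of them. We show that $p$ is empty. It suffices to show that otherwise $p$ is a condition, since every condition meets $O(b)$ or $O(\neg b)$.

So suppose $p_{<k}\in P_k$ but $c_k(p_{<k})\notin j_k(p)$. By (S) and symmetry, there is $r\le p_{<k}$ with $c_k(r)\in j_k(O(b))$. Put
$$r^+=r\cup(O(b)\setminus K_{<k}).$$
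This set satisfies the requirement for a condition at all levels up to and including $k$. By (F1), every condition contained in $r^+$, or in $r^+_{<i}$ for $i>k$, has a stem of level at least $k$, and therefore meets $O(b)$. So $(\dagger)$ and induction give the requirement at all higher levels, and moreover $r^+\le b$. Then $r\subseteq O(b)\cap p$, a contradiction.

Thus $h_m$ preserves complements. By (F2) it preserves meets of size at most $\lambda_m$. The assertion about kernels follows from (F1). ∎

For $s\in\mathbb S_m$, define a set of stems $[s]$ as follows. It has no stems of level below $m$. At level $m$ it consists of the stems below $(s,1)$. At a level $k>m$ it consists of the stems $(x,r,\dot q,l)$ with $r\subseteq\pi_x\big[[s]_{<k}\big]$. Since $\pi_{x^*}$ inverts $j_k$, the set $[s]$ is a condition.

**Lemma 7.2.** The map $s\mapsto[s]$ is a complete embedding of $\mathbb S_m$ into $P_\gamma$. Let $G$ be $P_\gamma$-generic, let $g_m$ be the induced $\mathbb S_m$-generic, and let $a_m$ be the code of the stage in $D_m$ that $g_m$ selects. Then:

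1. $a_m\subseteq a_k$ for $m<k<\gamma$;
2. every subset of $\lambda_m$ in $V[G]$ lies in $V[g_m]$.

*Proof.* The map preserves order. It preserves incompatibility by induction on the levels, because each $\pi_x$ is injective. It remains to find, for a condition $p$, a *reduct*: an $s$ such that $[s']$ meets $p$ for all $s'\le s$.

Take a stem of $p$ of some level $k\ge m$. If $k=m$, its $\mathbb S_m$-part is a reduct. Otherwise write it as $(x,\pi_N(r),\dot q,l)$, where $x$ is the point of $N$ and $r\in P_k\cap N$. By induction and elementarity, $r$ has a reduct $s\in N$. Every $s'\le s$ lies in $N$, since there are at most $\lambda_m$ of them. Then
$$\big(x,\ \pi_N(r\cap[s']_{<k}),\ \dot q,\ l\big)\in p\cap[s'].$$
So $s$ is a reduct of $p$.

(1) Let $x$ be the point selected by $g_k$, let $N$ be a model with point $x$, and let $\bar G\subseteq\pi_N(P_k)$ be the first component of $g_k$. By elementarity, $\bar G$ induces a generic $\bar g\subseteq\pi_N(\mathbb S_m)$.

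If $\pi_N(s)\in\bar g$, then $s'=(x,\pi_N([s]_{<k}),\dot1)$ belongs to $g_k$. Since $[s']\subseteq[s]$, we get $s\in g_m$. Hence $\pi_N^{-1}[\bar g]=g_m$.

The poset $P_y*\dot Q_{m,u_y}$ selected by $g_m$, and its name for the code, lie in $N\cap V_{\kappa_k}$. They are therefore fixed by $\pi_N$. So $\bar g$ and $g_m$ generate the same model and give the same code $a_m$. By the definition of $t_k$ below, the $u_x$-code given by $\bar G$ extends $a_m$. Finally, $a_k$ extends that $u_x$-code.

(2) Let $\dot Y$ name a subset of $\lambda_m$, and let $p$ be a condition. Take a stem $(s,l)\in p$ of level $k\ge m$. The values $h_k\|\xi\in\dot Y\|$ define a $K_k$-name. By Lemma 4.1 we may extend $l$ so that $(s,l)$ forces this name to equal an $\mathbb S_k$-name $\dot Z$.

Since $(s',1)\in h_k([s'])$ for all $s'$, the composition of the embedding with $h_k$ is the natural inclusion of $\mathrm{RO}(\mathbb S_k)$ in $\mathrm{RO}(K_k)$. By Lemma 7.1,
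$$(s,l)\in h_k\|\dot Y=\dot Z^{\dot g_k}\|.$$
So $p$ is compatible with a condition forcing $\dot Y\in V[\dot g_k]$.

By density, $Y\in V[g_k]$ for some $k\ge m$. If $k>m$, use the notation of (1). The forcing $\dot Q_{k,u_x}$ adds no subsets of $\pi_N(\Theta)>\lambda_m$, so $Y\in V[\bar G]$. The induction hypothesis for $P_k$, transferred by $\pi_N$, gives $Y\in V[\bar g]=V[g_m]$. ∎

**Definition of $t_\gamma$.** Let $\dot A_{t_\gamma}$ name the following function on $\Theta$. It begins with $\bigcup_{m<\gamma}a_m$ and continues with zeros up to $\sigma$. On $[\sigma,\Theta)$ it is the characteristic function of $G$, under a fixed surjection of this interval onto $P_\gamma$. Its Boolean values generate $\mathrm{RO}(P_\gamma)$.

**Lemma 7.3.** $P_\gamma$ forces $\Phi(\Theta)$. Hence $t_\gamma$ is a stage.

*Proof.* Let $\eta_m=\mathrm{dom}(a_m)<\lambda_m$. By Lemma 7.2, $V[G]$ and $V[a_m]$ have the same subsets of $\eta_m$. So $\Phi(\eta_m)$ holds in $V[G]$ for each $m<\gamma$.

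Below, cardinals written $\sigma^{+\xi}$ are computed in $V$. All the relevant posets lie in $V_\chi=W[C]_\chi$, so Theorem 5.1 is available. To verify the tree property, we apply that theorem below a condition that supposedly forces a counterexample.

*Case 1: $\gamma=m+1$.* The downward cones of stems of level $m$ are dense in $P_\gamma$. So $P_\gamma$ is equivalent to $K_m$. Below any stem, $K_m$ is a product of a poset of size at most $\lambda_m$ with $L_m$, and has size at most $\sigma^{++}$. In the extension, $|\lambda_m|\le\eta_m^+$ and $|\sigma|\le\eta_m^{++}$.

The limit cardinals in $(\eta_m,\Theta]$ are therefore exactly the $\nu=\sigma^{+\xi}$ with $\xi\le\rho$ a limit ordinal. Each is singular and satisfies $2^\nu\ge\Theta\ge\nu^{++}$.

For the tree property at $\nu^+$, let all the algebras in Theorem 5.1 be the completion of $K_m$ below a stem. Use identity maps and the cardinals $\sigma^{+k}$, $k<\xi$. Principal filters witness (c).

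*Case 2: $\gamma$ is a limit.* Put $\lambda=\sup_{m<\gamma}\lambda_m$. Since $\eta_m<\lambda_m<\eta_{m+1}$, the ordinal $\lambda$ is a singular cardinal in $V[G]$. The limit cardinals below it are covered by the statements $\Phi(\eta_m)$.

There are at most $\sigma^{+\gamma}$ stems, so $P_\gamma$ is $\sigma^{+\gamma+1}$-cc.

Let $x_k$ be the point selected by $g_k$. Given $\alpha<\sigma^{+\gamma}$ and a condition $p$, take $k$ with $\alpha<\Lambda_k$ and $p_{<k}\ne\emptyset$. Since $j_k(\alpha)\in\mathrm{dom}(\pi_{x^*})$, some stem of $p$ of level $k$ has a point $x$ with $\alpha\in\mathrm{dom}(\pi_x)$. By density, the sets $\mathrm{dom}(\pi_{x_k})$ cover $\sigma^{+\gamma}$. Each has size less than $\kappa_k$, so
$$(\lambda^+)^{V[G]}=\sigma^{+\gamma+1}.$$
The remaining limit cardinals are thus $\lambda$ and the $\sigma^{+\xi}$ with $\xi\in(\gamma,\rho]$ a limit ordinal. All are singular. Since $\sigma^{+3}$ has $\Theta$ subsets and now has size $\lambda$, each such cardinal $\nu$ satisfies $2^\nu\ge\Theta\ge\nu^{++}$.

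For the tree property, fix $b\ne0$, and put $B=\mathrm{RO}(P_\gamma)\restriction b$. Choose $m$ and a stem $w\in h_m(b)$. Let $B_0=\mathrm{RO}(K_m)\restriction w$, with the map $c\mapsto h_m(c)\wedge w$ and the cardinal $\lambda_m$. This satisfies (d).

* For $\sigma^{+\gamma+1}$, use these data at all indices $k\le m$. For $m<k<\gamma$, use $\mathrm{RO}(K_k)\restriction h_k(b)$, $h_k$ and $\lambda_k$. Lemma 7.1 gives (a) and (b), and principal filters give (c). Theorem 5.1 then applies to trees with levels of size at most $\lambda$, as needed.
* For $\sigma^{+\xi+1}$ with $\xi>\gamma$, use these data at index $0$. For $0<k<\xi$, use $B$, the identity map and $\sigma^{+k}$. For each stem $w'\in O(b)$, the set $\{c\le b:w'\in O(c)\}$ is a proper $\rho^+$-complete filter by Lemma 7.1. These filters cover $B\setminus\{0\}$, and there are at most $\sigma^{+\gamma}<\sigma^{+\xi}$ of them. This gives (c).

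In each case, $b$ does not force a counterexample to the tree property. ∎

This completes the recursion. Put $t^*=t_\rho$. Its code extends every $a_k$, and every subset of $\eta_k$ in its extension lies in $V[a_k]$. So whenever $b$ decides the stage $u'\in D_k$ selected at level $k$, we have $t^*\restriction b\le u'$, and hence $t^*\restriction b\in D_k$. Such $b$ are dense. The stage selected at level $0$ always extends $t$, so $t^*\le t$. Finally, $\eta_{t^*}=\Theta>\rho$. This proves Proposition 6.1, and with it the Main Theorem. ∎
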